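# An $n^{1/4-o(1)}$ lower bound on the directed flow-cut gap

Claude

*Autonomous unpublished manuscript*

## Abstract

We construct $n$-vertex directed acyclic networks in which the minimum multicut exceeds the maximum multicommodity flow by a factor of $n^{1/4}/2^{O(\sqrt{\log n})}$. The same bound holds for sparsest cut versus concurrent flow. The best previous lower bound for both problems was $\tilde\Omega(n^{1/7})$, proved by Chuzhoy and Khanna in 2007.

We also determine the optimal exponent in the number $k$ of demand pairs for networks of size polynomial in $k$. For every $\varepsilon>0$ there are such networks with gap $k^{1-\varepsilon}$, against the trivial upper bound $k$.

Both constructions start from the layered grid with quadratic weights that Kosowski, Uznański and Viennot used to prove hub labeling lower bounds.

## 1. Introduction

A *network* is a directed graph on $n$ vertices with arc capacities and $k$ source–sink pairs. Let $\mathrm{MF}$ be the maximum total flow that can be routed simultaneously between the pairs. A *multicut* is a set of arcs whose removal leaves no path from any source to its own sink. The *flow-cut gap* is the minimum capacity of a multicut divided by $\mathrm{MF}$. It equals the integrality gap of the standard linear program for Directed Multicut.

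For a set $S$ of arcs, let $\mathrm{sep}(S)$ be the number of pairs that $S$ separates. The *sparsest-cut gap* is $\min_S \mathrm{cap}(S)/\mathrm{sep}(S)$ divided by the largest rate that all pairs can route simultaneously.

### Previous results

In undirected graphs both gaps are $\Theta(\log n)$ in the worst case [LR99, GVY96, LLR95]. Their order of growth in directed graphs is a long-standing open problem.

- **Upper bounds.** The directed flow-cut gap was bounded by $\tilde O(\sqrt n)$ [CKR01], then $O(\sqrt n)$ [Gup03], then $\tilde O(n^{11/23})$ [AAC07]. In 2026 Bodwin and Samborska proved $n^{1/3+o(1)}$ for both gaps [BS26].
- **Lower bounds in $n$.** Chuzhoy and Khanna proved $\tilde\Omega(n^{1/7})$ for both gaps [CK09]. Bodwin, Hoppenworth and Trabelsi generalized the construction and recovered the same exponent [BHT23]. It is the best lower bound reported in [BS26] and [AF26].
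- **Bounds in $k$.** The flow-cut gap is at most $k$. Saks, Samorodnitsky and Zosin showed that it can be arbitrarily close to $k$ [SSZ04]. Their networks have exponential size, so the bound $\Omega(k)$ applies only when $k=O(\log n/\log\log n)$; see [BS26, Table 1].

### New results

Say that a network with $\mathrm{MF}>0$ has *strong gap at least $\gamma$* if
$$\mathrm{cap}(S)\ \ge\ \gamma\cdot \mathrm{MF}\cdot \mathrm{sep}(S)/k\qquad\text{for every } S.$$
Its flow-cut gap is then at least $\gamma$. So is its sparsest-cut gap, because the common rate is at most $\mathrm{MF}/k$.

**Theorem 1.** For every sufficiently large $n$ there is an acyclic $n$-vertex network with strong gap at least $n^{1/4}/2^{O(\sqrt{\log n})}$. The same holds for vertex cuts, with unit capacities on non-terminal vertices and undeletable terminals.

**Theorem 2.** For all integers $d\ge1$ and $s\ge2$ there is an acyclic network with $k=s^d$ pairs, $k^{O(d)}$ vertices, and strong gap at least $k/(1152\,d^3s^2)$.

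For fixed $d$, Theorem 2 gives gap $\Omega(k^{1-2/d})$ on polynomially many vertices. Hence **no upper bound of the form $k^{1-\varepsilon}n^{o(1)}$ holds**, for any $\varepsilon>0$. For $s=2$, it gives gap $\Omega(k/\log^3k)$ on $2^{O(\log^2k)}$ vertices.

Theorem 1 does not determine the exponent in $n$. It narrows the possible range from $[1/7,1/3]$ to $[1/4,1/3]$.

### Ideas and credit

Kosowski, Uznański and Viennot [KUV19] use a layered integer grid in which a step $a$ costs a constant plus $|a|^2$. As in Behrend's construction [Beh46], strict convexity makes any deviation from the straight path costly. We store the accumulated cost as a coordinate of the vertex. Each direction then has a potential, and a step in a different direction lowers that potential by a squared distance. Theorem 2 uses this grid almost directly.

Chuzhoy and Khanna already used vector labels to keep paths from switching between commodities, and randomness to make each commodity hard to cut. Theorem 1 follows that outline, with two changes that make the network much smaller.

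First, for a quadratic cost in the plane, the natural tube around a path of duration $L$ has cross-section $\sqrt L\times\sqrt L$. We use these $L$ positions to store a hop counter, so the counter needs no additional vertices.

Second, we let a path switch between nearby directions over short times. The tubes are nested across scales so that a switch either respects the counter or lowers a potential. About $L$ directions then fit in a four-dimensional box of side about $L$.

Allowing paths to overlap at many scales is an idea from the shortcut lower bounds of Bodwin and Hoppenworth [BH23]. The shape of our tubes, which we call planks, is borrowed from wave packets in Fourier analysis.

**Conventions.** We write $[N]=\{0,\dots,N-1\}$. The Euclidean and $\ell_1$ norms are $|\cdot|$ and $|\cdot|_1$. Floors of vectors are taken coordinatewise. Infinite capacities can be replaced by sufficiently large integers.

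## 2. Proof of Theorem 1

We construct a vertex-cut instance and convert it to arcs at the end. Let $\ell$ be a sufficiently large integer, and put
$$q=2^\ell,\qquad Q=4q,\qquad P=Q^2,\qquad m=2P,$$
$$L=P^\ell,\qquad T=m^\ell=2^\ell L,\qquad K=4\ell Q+8,\qquad R=KPT.$$
Thus $L=2^{2\ell^2+4\ell}$, and both $T$ and $R$ are $2^{O(\ell)}L$.

### 2.1 Directions and coordinates

A *direction* is a sequence $\theta=(\theta_1,\dots,\theta_\ell)$ with each $\theta_i\in[q]^2$. There are $q^{2\ell}=L/16^\ell$ directions. For $0\le j\le\ell$ define
$$a_j(\theta)=\sum_{i=1}^{j}\theta_iQ^{j-i}\in\mathbb Z^2,\qquad \alpha(\theta)=a_\ell(\theta)/Q^\ell .$$
The vector $a_j(\theta)$ and the prefix $(\theta_1,\dots,\theta_j)$ determine each other. Since $(q-1)/(Q-1)<1/4$,
$$Q^j\alpha(\theta)-a_j(\theta)\in[0,\tfrac14]^2. \tag{1}$$
In particular $\alpha(\theta)\in[0,\frac14]^2$ and $a_j(\theta)\in[0,Q^j/4]^2$.

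Time ranges over $[T]$. A *$j$-window* is a maximal set of times on which $\lfloor t/m^j\rfloor$ is constant. For $1\le u<T$, the step from time $u-1$ to time $u$ has *level* $\lambda(u)=j$ if $m^{j-1}$ divides $u$ but $m^j$ does not. Steps inside a $j$-window have level at most $j$. A step between two consecutive $(j-1)$-windows of the same $j$-window has level exactly $j$.

On a step of level $j$, a direction moves according to its first $j$ entries and pays a quadratic cost. Its total displacement and cost are
$$X_\theta(t)=K\sum_{u=1}^{t}Q^{\lambda(u)}a_{\lambda(u)}(\theta),\qquad Z_\theta(t)=K\sum_{u=1}^{t}|a_{\lambda(u)}(\theta)|^2 .$$

Let $U=[T]\times\mathbb Z^2\times\mathbb Z$. For a point $v=(t,x,w)\in U$, put $y_\theta(v)=x-X_\theta(t)$. Expand this vector uniquely as
$$y_\theta(v)=\sum_{i=0}^{\ell}y_iQ^i,\qquad y_0,\dots,y_{\ell-1}\in[Q]^2,\quad y_\ell\in\mathbb Z^2 .$$
Define the integer *height* $H_\theta$ and an approximation $\Lambda_\theta$ to it by
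$$H_\theta(v)=Z_\theta(t)-w+2\sum_{i=0}^{\ell}\langle a_i(\theta),y_i\rangle,$$
$$\Lambda_\theta(v)=Z_\theta(t)-w+2\langle\alpha(\theta),y_\theta(v)\rangle .$$
Their difference is $\Lambda_\theta-H_\theta=2\sum_{i<\ell}\langle Q^i\alpha(\theta)-a_i(\theta),y_i\rangle$. So (1) gives
$$0\le\Lambda_\theta-H_\theta\le\ell Q. \tag{2}$$
For each $\theta$, the map $v\mapsto(t,y_\theta(v),H_\theta(v))$ is a bijection from $U$ to $U$.

### 2.2 Planks

For $0\le j\le \ell$, partition $U$ according to the value of
$$\big(\lfloor t/m^j\rfloor,\ \lfloor y_\theta(v)/Q^j\rfloor,\ H_\theta(v)\big). \tag{3}$$

**Lemma 3.** This partition depends only on $(\theta_1,\dots,\theta_j)$.

*Proof.* Let $\theta'$ have the same first $j$ entries as $\theta$, and fix a $j$-window. Only steps of level greater than $j$ contribute to $X_\theta-X_{\theta'}$ and to $Z_\theta-Z_{\theta'}$. So both differences are constant on the window, and the first lies in $Q^j\mathbb Z^2$.

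On the window, therefore, $y_\theta$ and $y_{\theta'}$ have the same digits $y_0,\dots,y_{j-1}$. Also, $\lfloor y_{\theta'}/Q^j\rfloor$ is a fixed translate of $\lfloor y_\theta/Q^j\rfloor$.

In $H_{\theta'}-H_\theta$ the terms with $i<j$ cancel. The remaining terms are determined by $\lfloor y_\theta/Q^j\rfloor$. Hence the triple (3) for $\theta$ determines the triple for $\theta'$. The converse holds by symmetry. ∎

We call the parts the *planks of level $j$ and type $(\theta_1,\dots,\theta_j)$*. Planks of different types are regarded as different objects. Planks of level $0$ have empty type and are single points.

Let $B$ be a plank of level $j\ge1$ and type $(\theta_1,\dots,\theta_j)$. Its *children* are the planks of level $j-1$ and type $(\theta_1,\dots,\theta_{j-1})$ that it contains. Two facts follow from (3).

- The children partition $B$. They form $m$ *columns*, one for each $(j-1)$-window in the window of $B$. Each column has $Q^2=P$ children. We number the columns by $[m]$ in time order.
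- Each plank of level $j-1$ is a child of exactly $q^2$ planks, one for each extension of its type.

The next lemma is where convexity is used.

**Lemma 4.** Let $B$ be a plank of level $j\ge1$. Let $v,v'\in B$, with $v$ in an earlier column than $v'$. If a direction $\theta'$ does not extend the type of $B$, then
$$H_{\theta'}(v')\le H_{\theta'}(v)-1 .$$

*Proof.* Choose a direction $\theta$ extending the type of $B$. Write $a_i,\alpha$ for the data of $\theta$ and $a_i',\alpha'$ for those of $\theta'$. Put $\delta_i=a_i-a_i'$, so that $\delta_j\ne0$. For a function $g$ on $U$, write $\Delta g=g(v')-g(v)$.

Since $y_{\theta'}=y_\theta+X_\theta-X_{\theta'}$,
$$\Lambda_{\theta'}-\Lambda_\theta=2\langle\alpha'-\alpha,\,y_\theta\rangle+\Big(2\langle\alpha',X_\theta-X_{\theta'}\rangle+Z_{\theta'}-Z_\theta\Big). \tag{4}$$
We bound the change in each of the two terms, using $|\delta|_1\le|\delta|^2$ for integer vectors $\delta$.

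Each coordinate of $\Delta y_\theta$ has absolute value less than $Q^j$. By (1), $Q^j|\alpha'-\alpha|_1\le|\delta_j|_1+\frac12$. So the first term of (4) increases by at most $2|\delta_j|_1+1\le3|\delta_j|^2$.

The second term depends only on time. By (1), a step of level $i$ changes it by
$$\begin{aligned}
K\big(2\langle Q^i\alpha',\delta_i\rangle+|a_i'|^2-|a_i|^2\big)
&=K\big(2\langle Q^i\alpha'-a_i',\delta_i\rangle-|\delta_i|^2\big)\\
&\le K\big(\tfrac12|\delta_i|_1-|\delta_i|^2\big)\ \le\ -\tfrac K2|\delta_i|^2 .
\end{aligned}$$
So no step increases it. At least one step between $v$ and $v'$ has level $j$. Therefore
$$\Delta\Lambda_{\theta'}-\Delta\Lambda_\theta\le\big(3-\tfrac K2\big)|\delta_j|^2\le-(2\ell Q+1).$$
Finally, $\Delta H_\theta=0$. Applying (2) to both directions gives
$$\Delta H_{\theta'}\le\Delta\Lambda_{\theta'}-\Delta\Lambda_\theta+2\ell Q\le-1. \qquad∎$$

### 2.3 The network

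**Vertices.** A plank of level $\ell$ and type $\theta$ is *active* if its points satisfy $y_\theta\in[R]^2$ and $H_\theta\in[R]$. Recursively, the children of an active plank are active. Since $Q^\ell$ divides $R$, there are exactly $R^2/L$ active level-$\ell$ planks for each direction $\theta$ and height $h\in[R]$.

Let $V$ be the union of the active planks. These points are the non-terminal vertices, and each has capacity $1$.

We bound $|V|$. There are at most $m^{\ell-j+1}$ steps of level $j$. Each adds at most $KP^j/4$ to $Z_\theta$ and to each coordinate of $X_\theta$. These three quantities therefore lie between $0$ and
$$\frac K4\sum_{j=1}^{\ell}2^{\ell-j+1}P^{\ell+1}<R/2 .$$
On an active level-$\ell$ plank of type $\theta$ we also have $0\le2\sum_i\langle a_i,y_i\rangle\le2\langle\alpha,y_\theta\rangle<R$. So every $(t,x,w)\in V$ has $x\in[2R]^2$ and $-R<w<2R$. Hence
$$|V|\le12\,TR^3. \tag{5}$$

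Planks of one type are disjoint, and each level has at most $L$ types. So each level has at most $|V|L=2^{O(\ell^2)}$ active planks. Since $P=4^{\ell+2}$ and $\ell$ is large,
$$\text{each level has at most }2^P\text{ active planks.} \tag{6}$$

**Counters.** A *labeling* chooses, for each plank $B$ of positive level and each column $\tau\in[m]$, an ordering
$$B[\tau,0],\ \dots,\ B[\tau,P-1]$$
of the children in that column. We will fix the labeling in Lemma 6.

For a plank $B$ of level $j$, define its *counter* $c_B:B\to[P^j]$ recursively. At level $0$ it is $0$. At positive levels,
$$c_B(v)=bP^{j-1}+c_{B[\tau,b]}(v)\qquad\text{for }v\in B[\tau,b].$$
For a direction $\theta$, define the potential
$$F_\theta(v)=L\cdot H_\theta(v)+c_A(v),$$
where $A$ is the level-$\ell$ plank of type $\theta$ containing $v$, whether or not it is active.

**Arcs.** For each active plank $B$ of positive level and all $v,v'\in B$, add the arc $v\to v'$ if $v$ is in an earlier column than $v'$ and $c_B(v')=c_B(v)+1$.

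**Pairs.** For each direction $\theta$ and each $h\in[R]$, add a new source and a new sink. The source has an arc to every $v\in V$ with $F_\theta(v)=Lh$. The sink has an arc from every $v\in V$ with $F_\theta(v)=Lh+L-1$. The number of pairs is
$$k=RL/16^\ell. \tag{7}$$
The network is acyclic, because arcs within $V$ increase time.

### 2.4 The flow is small

**Lemma 5.** For every labeling, each path from a source to its own sink contains at least $L$ vertices of $V$. Consequently $\mathrm{MF}\le|V|/L$.

*Proof.* Let $v\to v'$ be an arc created by a plank $B$, and let $\theta$ be any direction. We claim that $F_\theta(v')\le F_\theta(v)+1$.

Suppose $\theta$ extends the type of $B$. Then $B$ is equal to, or a descendant of, a level-$\ell$ plank $A$ of type $\theta$. Both $H_\theta$ and $c_A-c_B$ are constant on $B$. So $F_\theta$ increases by exactly $1$.

Otherwise, $H_\theta$ drops by at least $1$ by Lemma 4, while the counter term increases by at most $L-1$. So $F_\theta$ decreases. This proves the claim.

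The internal vertices of a source–sink path all lie in $V$. For the pair $(\theta,h)$, the potential $F_\theta$ must rise by $L-1$ along them, so there are at least $L$ of them. Each unit of flow thus uses at least $L$ of the $|V|$ units of capacity. ∎

### 2.5 Every cut is large

A *staircase* is a sequence $(\tau_0,b_0),\dots,(\tau_{P-1},b_{P-1})$ in $[m]\times[P]$ such that
$$\tau_0<\dots<\tau_{P-1}\qquad\text{and}\qquad b_i=\tau_i-i .$$
A staircase is determined by a subset of $[m]$, so there are at most $2^m=4^P$ staircases. In a plank $B$, the staircase *selects* the $P$ children $B[\tau_i,b_i]$.

**Lemma 6.** There is a labeling with the following property. Take any $a\ge1$ distinct active planks of the same positive level, and any staircase in each. Then at least $2^{-12}aP$ distinct planks are selected.

*Proof.* For each active plank $B$ and each column of $B$, choose the ordering uniformly at random. Make all these choices independently, even when different planks have a column with the same children. Label inactive planks arbitrarily.

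Fix the level, the $a$ planks and their staircases. Put $N=aP$ and $\eta=2^{-10}$. The $N$ selections come from distinct (plank, column) pairs. So they are independent, and each is uniform among the $P$ children in its column.

Reveal the selections in a fixed order. Call a selection a *repeat* if the selected plank was selected earlier. Call it *crowded* if at least $\eta P$ of the children in its column were selected earlier. Conditioned on any history, the next selection is an uncrowded repeat with probability at most $\eta$.

Let $D$ be the final number of distinct selected planks. Each of them has $q^2\le P$ parents, so it lies in at most $P$ of the $N$ columns. By double counting, at most $DP/(\eta P)=D/\eta$ selections are crowded.

Suppose $D\le\eta N/4=2^{-12}N$. Then at most $N/4$ selections are crowded, and at most $N/4$ are not repeats. So at least $N/2$ are uncrowded repeats. A union bound over their positions shows that this has probability at most
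$$2^N\eta^{N/2}=2^{-4N}.$$

For a given level and a given $a$, (6) shows that there are at most $(2^P)^a(4^P)^a=2^{3N}$ choices of planks and staircases. The total failure probability is therefore at most $\ell\sum_{a\ge1}2^{-aP}<1$. ∎

Fix such a labeling.

**Lemma 7.** Every $S\subseteq V$ satisfies $|S|\ge2^{-12\ell}R^2\,\mathrm{sep}(S)$.

*Proof.* Call an active plank $B$ of level $j$ *open* if the network has a path in $B\setminus S$ along which $c_B$ takes the values $0,1,\dots,P^j-1$ in order. Otherwise call it *blocked*. Let $\beta_j$ be the number of blocked planks of level $j$. Then $\beta_0=|S|$.

An open level-$\ell$ plank of type $\theta$ and height $h$ connects the pair $(\theta,h)$. So if $S$ separates that pair, all $R^2/L$ active planks of that type and height are blocked. Thus
$$\beta_\ell\ge\mathrm{sep}(S)\,R^2/L .$$

We claim that every blocked plank $B$ of level $j\ge1$ has a staircase that selects only blocked children. Start with $b=0$ and scan the columns $\tau=0,1,\dots$ in order. If $B[\tau,b]$ is open, record a success and increase $b$ by one. Otherwise record a failure. Stop after $P$ successes or $P$ failures. This takes at most $2P-1<m$ columns.

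Suppose there are $P$ successes. They give open children with labels $0,\dots,P-1$ in strictly increasing columns. The path through the child with label $b$ ends at $c_B=(b+1)P^{j-1}-1$. The path through the next child starts at $c_B=(b+1)P^{j-1}$. So $B$ supplies an arc joining the two paths. Concatenating all of them shows that $B$ is open, a contradiction.

There are therefore $P$ failures. If failure number $i\in[P]$ occurs in column $\tau_i$, then exactly $\tau_i-i$ successes precede it. So the failures form a staircase, which proves the claim.

Apply Lemma 6 to all blocked planks of level $j$ with these staircases. It gives $\beta_{j-1}\ge2^{-12}P\beta_j$. Hence
$$|S|=\beta_0\ge2^{-12\ell}L\,\beta_\ell\ge2^{-12\ell}R^2\,\mathrm{sep}(S). \qquad∎$$

### 2.6 Completing the proof

Lemma 7 with $S=\emptyset$ shows that every pair is connected, so $\mathrm{MF}>0$. By Lemmas 5 and 7, together with (5) and (7), the strong gap is at least
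$$\frac{2^{-12\ell}R^2k}{|V|/L}\ \ge\ \frac{2^{-16\ell}R^3L^2}{12\,TR^3}\ =\ \frac{L}{12\cdot2^{17\ell}} .$$

For arc capacities, replace each $v\in V$ by an arc $v^{\rm in}\to v^{\rm out}$ of capacity $1$. Arcs into $v$ now enter $v^{\rm in}$, arcs out of $v$ now leave $v^{\rm out}$, and all of these get infinite capacity. This preserves flows and finite-capacity cuts.

Either version has at most
$$n_\ell:=26\,TR^3=26\,K^3P^3\,16^\ell L^4=2^{O(\ell)}L^4$$
vertices. We have $\log_2n_\ell=8\ell^2+O(\ell)$, so $n_{\ell+1}/n_\ell=2^{O(\ell)}$.

Given $n$, take the largest $\ell$ with $n_\ell\le n$ and pad with isolated vertices. Then $\ell=\Theta(\sqrt{\log n})$ and $L\ge n^{1/4}2^{-O(\ell)}$. This proves Theorem 1. ∎

**Two further consequences.** Bodwin and Samborska also bound the gap by $W^{1/2}n^{o(1)}$, where $W$ is the total weight of an optimal fractional multicut. Our vertex instance has $W\le|V|/L\le2^{O(\ell)}L^3$. So its gap is at least $W^{1/3}n^{-o(1)}$.

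They also obtain one-way low-diameter decompositions with loss $n^{1/3+o(1)}$. In our arc instance, give length $1$ to the unit-capacity arcs and length $0$ to the rest. Consider a random cut that separates all pairs at distance at least $L$ and contains each arc with probability at most $\rho\cdot\text{length}/L$. It is a multicut of expected capacity at most $\rho|V|/L$. By Lemma 7, the loss satisfies $\rho\ge n^{1/4-o(1)}$.

## 3. Proof of Theorem 2

This section is independent of Section 2 and uses its own parameters. Put
$$k=s^d,\qquad T=48dk,\qquad X=dsT,\qquad R=3d^2s^2T,\qquad \Omega=[T]\times[X]^d .$$

### 3.1 The network and its flow

The non-terminal vertices are the triples $(t,x,r)$ with $(t,x)\in\Omega$ and $r\in\{-R,\dots,R\}$. There are two kinds of arcs, each present whenever both endpoints exist.

- *Unit arcs* $(t,x,r)\to(t,x,r+1)$ have capacity $1$.
- *Free arcs* $(t,x,r)\to\big(t+1,\ x+a,\ r-\sum_i\binom{a_i}{2}\big)$, for $a\in\{0,\dots,s\}^d$, have infinite capacity.

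Every arc increases $(t,r)$ lexicographically, so the graph is acyclic. For $\theta\in[s]^d$ define
$$f_\theta(t,x,r)=r+\langle\theta,x\rangle-t\sum_i\binom{\theta_i+1}{2}.$$
A unit arc increases $f_\theta$ by $1$. A free arc with step $a$ changes it by
$$-\tfrac12\sum_i(a_i-\theta_i)(a_i-\theta_i-1)\ \le\ 0, \tag{8}$$
with equality when $a-\theta\in\{0,1\}^d$.

We have $|f_\theta-r|\le dsX+ds^2T\le R-k$. So above every point of $\Omega$, the function $f_\theta$ takes each of the values $0,\dots,k$.

There is one pair for each $\theta$. Its source has infinite-capacity arcs to all vertices with $f_\theta=0$. Its sink has infinite-capacity arcs from all vertices with $f_\theta=k$. Every pair is connected. By (8), every path from a source to its own sink uses at least $k$ unit arcs. Hence
$$0<\mathrm{MF}\le2R|\Omega|/k=288\,d^3s^2|\Omega| . \tag{9}$$

### 3.2 A cut contains a nearly flat surface for each separated pair

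Let $S$ be a set of unit arcs that separates the pair $\theta$. For $z\in\Omega$, let $h_\theta(z)$ be the largest value of $f_\theta$ at a vertex $(z,r)$ reachable from the source of $\theta$ after deleting $S$.

No arc raises $f_\theta$ by more than $1$, and the sink is unreachable. So $0\le h_\theta(z)<k$. By maximality, the unit arc leaving the maximizing vertex belongs to $S$. Call this arc $E_\theta(z)$.

Let $e_1,\dots,e_d$ be the spatial unit vectors. Put $v_0=(1,\theta)$ and $v_i=(1,\theta+e_i)$ for $1\le i\le d$. For each $v\in\{v_0,\dots,v_d\}$, the equality case of (8) gives
$$h_\theta(z+v)\ge h_\theta(z)\qquad\text{whenever } z,\ z+v\in\Omega .$$
At most $(1/T+ds/X)|\Omega|=2|\Omega|/T$ points $z\in\Omega$ have $z-v\notin\Omega$. So $\Omega$ splits into at most that many maximal progressions with difference $v$. Telescoping along each progression gives
$$\sum_{z:\ z,\,z+v\in\Omega}|h_\theta(z+v)-h_\theta(z)|\le2k|\Omega|/T. \tag{10}$$

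Now consider neighbors $z,z+e_i\in\Omega$. If $z-v_0\in\Omega$, compare both with $z-v_0$, using $z+e_i=(z-v_0)+v_i$. Otherwise bound their difference by $k$; this case covers at most $2|\Omega|/T$ points. Applying (10) to $v_0$ and $v_i$ gives
$$\sum_{z:\ z,\,z+e_i\in\Omega}|h_\theta(z+e_i)-h_\theta(z)|\le\frac{6k|\Omega|}{T}=\frac{|\Omega|}{8d}. \tag{11}$$

Call $z$ *good for $\theta$* if
$$|h_\theta(z+ue_i)-h_\theta(z)|<|u|/2$$
for every $i$ and every nonzero integer $u$ with $z+ue_i\in\Omega$.

**Lemma 8.** At least half of the points of $\Omega$ are good for $\theta$.

*Proof.* We use the covering argument behind the Hardy–Littlewood maximal inequality. Fix a line of $\Omega$ parallel to $e_i$, and let $\nu$ be the total variation of $h_\theta$ along it. Consider the points of the line that violate the condition for this $i$ and some $u>0$.

Repeatedly take the first such point $z$ that is not yet covered, choose a witness $u$, and cover $z,\dots,z+(u-1)e_i$. The segments from $z$ to $z+ue_i$ have disjoint interiors, and each carries variation at least $u/2$. So at most $2\nu$ points are covered.

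The case $u<0$ is symmetric. Summing over all lines and all $i$, (11) shows that at most $4d\cdot|\Omega|/(8d)=|\Omega|/2$ points are not good. ∎

### 3.3 Different surfaces barely overlap

We finish by counting pairwise intersections, as in Córdoba's Kakeya argument [Cór77]. For each separated pair $\theta$, put
$$S_\theta=\{E_\theta(z): z\text{ is good for }\theta\}\subseteq S .$$
Lemma 8 gives $|S_\theta|\ge|\Omega|/2$.

Let $\theta\ne\theta'$ both be separated, and choose $i$ with $\theta_i\ne\theta_i'$. Suppose $S_\theta\cap S_{\theta'}$ contains arcs above both $z$ and $z'=z+ue_i$, with $u\ne0$. Evaluating $f_\theta-f_{\theta'}$ at the tails of these two arcs gives
$$(\theta_i-\theta_i')\,u=\big(h_\theta(z')-h_\theta(z)\big)-\big(h_{\theta'}(z')-h_{\theta'}(z)\big).$$
The left side has absolute value at least $|u|$. The right side has absolute value less than $|u|$, because $z$ is good for both $\theta$ and $\theta'$. This is a contradiction.

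So each line parallel to $e_i$ carries at most one common arc, and $|S_\theta\cap S_{\theta'}|\le|\Omega|/X$.

Write $p=\mathrm{sep}(S)$, and note that $p\le k\le X/2$. By inclusion–exclusion,
$$|S|\ \ge\ \frac{p|\Omega|}{2}-\binom p2\frac{|\Omega|}{X}\ \ge\ \frac{p|\Omega|}{4}.$$
Together with (9), this gives strong gap at least $k/(1152\,d^3s^2)$. The network has $(2R+1)TX^d+2k=k^{O(d)}$ vertices. This proves Theorem 2. ∎
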